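\documentclass[11pt, leqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{mathtools}
\usepackage{hyperref}
\hypersetup{hidelinks}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\title{Sums of Hecke Eigenvalues at the Fourth Root of the Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write \(\lambda_f(n)\) for the normalised Hecke eigenvalues of a level one cusp form \(f\) of weight \(k\). We prove that \(\sum_{n\leq x}\lambda_f(n)\ll x^{1-\delta}\), with \(\delta=\delta(\epsilon)>0\), for every \(f\) and every \(x\geq k^{1/2+\epsilon}\). This is the fourth root of the analytic conductor, as in Burgess's theorem on character sums. The Weyl bound gives only the range \(x\geq k^{2/3+\epsilon}\). We also show that any two distinct eigenforms, holomorphic or Maass, with parameters at most \(K\) have orthogonal eigenvalues from length \(K^{1+\epsilon}\) onwards. As an application, the first negative eigenvalue of \(f\) occurs at some \(n\ll k^{3/8+\epsilon}\), where the best published exponent was \(3/4\).
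\end{abstract}

\maketitle

\section{Introduction}

For an even integer \(k\), write \(\mathcal B_k\) for the set of holomorphic Hecke cusp forms of weight \(k\) on \(\mathrm{SL}_2(\mathbb Z)\), each scaled so that
\[f(z)=\sum_{n\geq1}\lambda_f(n)n^{(k-1)/2}e(nz),\qquad \lambda_f(1)=1.\]
Our subject is the size of
\[S(x,f)\coloneqq\sum_{n\leq x}\lambda_f(n)\]
for an individual form of large weight. Deligne's bound gives \(S(x,f)\ll x\log x\). The basic problem is to decide how large \(x\) must be, in terms of \(k\), before this can be improved.

A good deal is known on average over \(\mathcal B_k\). Carmichael \cite{car1,car2} studied the sums over \(x\leq n\leq 2x\). He found that their mean square has order \(x\) when \(x\leq k^{2-o(1)}\), and is \(x^{1/2+o(1)}\) when \(k^2/(8\pi^2)\leq x\leq k^{12/5-\epsilon}\). Low moments are treated in \cite{hlw} and \cite{xuzheng}. For very long sums there is also a strong pointwise estimate. Hafner and Ivi\'c \cite{hafnerivic} proved \(S(x,f)\ll_f x^{1/3}\), and \cite[Theorem 1.1]{car2} gives \(O(x^{1/3+\epsilon})\) for the dyadic sums, uniformly in \(f\), once \(x\geq k^2/(8\pi^2)\).

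Every form should exhibit cancellation much earlier than this. Assuming the Riemann hypothesis for \(L(s,f)\), Lamzouri \cite{lamzouri} showed that \(S(x,f)=o(x\log x)\) whenever \(\log x/\log\log k\to\infty\). Unconditional ranges have come from bounds for \(L(s,f)\), whose analytic conductor is \(\asymp k^2\). The convexity bound gives cancellation for \(x\geq k^{1+\epsilon}\). The Weyl bound
\begin{equation}\label{weyl}
L(\tfrac12+it,f)\ll(k+|t|)^{1/3+\epsilon}
\end{equation}
of Jutila and Motohashi \cite{jm}, which extends work of Ivi\'c \cite{ivic} and Peng \cite{peng}, gives it for \(x\geq k^{2/3+\epsilon}\). To our knowledge the exponent \(2/3\) has not been improved. (For a \emph{fixed} form twisted by \(n^{it}\), the corresponding barrier has been passed, see \cite{hmq} and \cite{hmss}.)

For a Dirichlet character of prime modulus \(p\), Burgess \cite{burgess} obtained cancellation in sums of length \(p^{1/4+\epsilon}\). In this paper we reach the same power of the conductor for \(S(x,f)\), that is, the length \(k^{1/2+\epsilon}\).

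\subsection{Statement of Results}

\begin{remark}
Unless we say otherwise, implied constants depend only on \(\epsilon\). In particular they never depend on the forms.
\end{remark}

The method treats Maass forms as well. Let \(\mathcal B\) be the set of all normalised Hecke cusp forms on \(\mathrm{SL}_2(\mathbb Z)\), holomorphic or Maass. Put \(\nu_f=(k-1)/2\) if \(f\in\mathcal B_k\), and \(\nu_f=ir\) with \(r>0\) if \(f\) is a Maass form with Laplace eigenvalue \(1/4+r^2\).

\begin{theorem}\label{thmsum}
For each \(\epsilon>0\) there is \(\delta>0\) such that
\[S(x,f)\ll x^{1-\delta}\]
for all \(f\in\mathcal B\) and all \(x\geq|\nu_f|^{1/2+\epsilon}\). In particular this holds for \(f\in\mathcal B_k\) and \(x\geq k^{1/2+\epsilon}\).
\end{theorem}

There is a companion result for pairs of forms. Write \(c_f=L(1,\mathrm{sym}^2f)/\zeta(2)\).

\begin{theorem}\label{thmorth}
For each \(\epsilon>0\) there is \(\delta>0\) with the following property. If \(f,g\in\mathcal B\) satisfy \(|\nu_f|,|\nu_g|\leq K\), and \(x\geq K^{1+\epsilon}\), then
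\[\sum_{n\leq x}\lambda_f(n)\lambda_g(n)=\mathbf 1_{f=g}\,c_fx+O(x^{1-\delta}).\]
\end{theorem}

The conductor of \(L(s,f\times g)\) can be as large as \(K^4\). In that case convexity requires \(x\geq K^{2+\epsilon}\), and bounds of Weyl strength, such as those in \cite{lly}, \cite{bjn} and \cite{wang}, correspond to \(x\geq K^{4/3+\epsilon}\). We record three consequences.

\begin{theorem}\label{thmapps}
Let \(\epsilon>0\).
\begin{enumerate}[label=(\roman*)]
\item\label{appi} For each \(f\in\mathcal B_k\) there is an integer \(n\ll k^{3/8+\epsilon}\) with \(\lambda_f(n)<0\).
\item\label{appii} If \(f,g\in\mathcal B\) are distinct and \(|\nu_f|,|\nu_g|\leq K\), then \(\lambda_f(p)\neq\lambda_g(p)\) for some prime \(p\ll K^{1+\epsilon}\).
\item\label{appiii} There is an absolute constant \(c>0\) such that for \(1/2<\sigma<1\) and \(f\in\mathcal B\),
\[L(\sigma,f)\ll_\sigma|\nu_f|^{\frac23(1-\sigma)-c(\sigma-\frac12)(1-\sigma)}.\]
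\end{enumerate}
\end{theorem}

Part \ref{appi} halves the exponent in Matom\"aki's bound \(k^{3/4}\) \cite{matomaki}, which improved on \cite{klsw} and is quoted as the record in \cite{lamzouri2}. (Her argument combined with (\ref{weyl}) would give \(k^{1/2+\epsilon}\).) Part \ref{appii} is known when \(\nu_f=\nu_g\), see \cite{junglee} for a sharper result on Maass forms. The point here is that the weights or Laplace eigenvalues may differ. In part \ref{appiii}, the exponent \(\frac23(1-\sigma)\) is the one that follows from the Weyl bound by interpolation.

\begin{remark}
The saving is small: the proof gives \(\delta=\exp(-O(1/\epsilon))\) as \(\epsilon\to0\). We do not improve (\ref{weyl}) on the critical line itself, nor the exponent \(1/3\) of Hafner and Ivi\'c.
\end{remark}

All of these results rest on an inequality for Dirichlet polynomials with arbitrary coefficients. The classical mean value theorem bounds the integral of a product of two short polynomials over a range of length \(T\) by \(O(T\|a\|\|b\|)\), where \(\|\cdot\|\) is the \(\ell^2\) norm. We show that a slowly oscillating, non-polynomial factor in the integrand forces a power saving.

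\begin{theorem}\label{thmmvt}
Let \(0<\eta<1/2\), let \(d\geq1+2/\eta\) be an integer, and put \(\delta_0=\eta/(d2^{d+2})\). Let \(w\) be a smooth function supported in \([1/2,2]\), and let \(\psi\) be a smooth real function on \([1/4,4]\). Assume that \(w^{(j)}\ll_j1\) and \(\psi^{(j)}\ll_j1\) for all \(j\geq0\), and that \(|\psi^{(d)}|\gg1\) throughout \([1/4,4]\). Suppose \(T\geq2\) and \(T^\eta\leq H\leq T^{1-\eta}\). Then for \(M\geq1\), any integer \(\ell\geq1\) and any complex numbers \(a_m,b_n\),
\[\sum_{\substack{m,n\leq M\\ m\equiv n\Mod\ell}}a_mb_n\int w\Big(\frac tT\Big)e^{iH\psi(t/T)}\Big(\frac mn\Big)^{it}dt\ll\Big(T^{1-\delta_0}+\frac{T^\eta M}{\ell}\Big)\|a\|\|b\|.\]
The implied constant depends only on \(\eta\), \(d\) and the constants in the hypotheses.
\end{theorem}

Let us indicate where the exponent \(1/2\) comes from. By the Hecke relations, \(S(x,f)^2\) is essentially a correlation of length \(N=x^2\) between \(\lambda_f\) and the divisor function. These two sequences satisfy the same additively twisted functional equations, apart from their gamma factors. At height \(t\) well above \(k\), the quotient of the gamma factors is roughly \(\exp(ik^2/4t)\), which is a factor of the kind in Theorem \ref{thmmvt}. The heights that occur are slightly below \(N\), so we need \(x^2\) to be slightly above \(k\).

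\section{Preliminaries}\label{secprelim}

We call a smooth function \emph{flat} if it and each of its partial derivatives are bounded independently of the large parameters. A quantity is \emph{negligible} if it is smaller than any fixed negative power of the main parameter (\(N\) or \(T\)). We write \(\tilde V(s)=\int_0^\infty V(y)y^{s-1}dy\), and \(\sum^*_{a\Mod q}\) for a sum over reduced residues.

\subsection{Hecke Eigenvalues}

Let \(\mathcal E=\{E_r:r\in\mathbb R\}\) be the family of Eisenstein series, for which
\[\lambda_{E_r}(n)=\sum_{ab=n}(a/b)^{ir},\qquad\nu_{E_r}=ir.\]
For \(g\in\mathcal B\cup\mathcal E\) the numbers \(\lambda_g(n)\) are real, and
\begin{equation}\label{hecke}
\lambda_g(m)\lambda_g(n)=\sum_{l\mid(m,n)}\lambda_g(mn/l^2).
\end{equation}
For all \(y\geq1\) and \(\epsilon>0\) we have
\begin{equation}\label{meansquare}
\sum_{n\leq y}\lambda_g(n)^2\ll y^{1+\epsilon}(1+|\nu_g|)^\epsilon.
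\end{equation}
This is due to Iwaniec \cite{iwaniec} for Maass forms, and follows from the divisor bound otherwise. For \(f\in\mathcal B\) we have \(|\nu_f|^{-\epsilon}\ll c_f\ll|\nu_f|^\epsilon\), the lower bound being that of Hoffstein and Lockhart \cite{hl}.

For \(f\in\mathcal B\) and \(g\in\mathcal B\cup\mathcal E\) one has \(\sum\lambda_f(n)\lambda_g(n)n^{-s}=L(s,f\times g)/\zeta(2s)\). In \(\Re s\geq1/2\) this function is holomorphic, except for a simple pole at \(s=1\) with residue \(c_f\) when \(f=g\). At \(s=1/2+it\) the analytic conductor of \(L(s,f\times g)\) is
\[\ll(1+|t|+|\nu_f+\nu_g|)^2(1+|t|+|\nu_f-\nu_g|)^2.\]
Thus if \(|\nu_f|,|\nu_g|\leq K\), then (\ref{meansquare}) and the convexity principle \cite[Ch.~5]{ik} give
\begin{equation}\label{convexity}
L(\tfrac12+it,f\times g)\ll\big((1+|t|)^2K+|\nu_f^2-\nu_g^2|\big)^{1/2+\epsilon}.
\end{equation}

\subsection{Vorono\"i Summation}

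Let \(g\in\mathcal B\cup\mathcal E\) and \(\nu=\nu_g\). Define
\begin{gather*}
G(s)=2(2\pi)^{2s-2}\Gamma(1-s+\nu)\Gamma(1-s-\nu),\\
\gamma_g^-(s)=-G(s)\cos\pi s,\qquad\gamma_g^+(s)=\iota_gG(s)\cos\pi\nu,
\end{gather*}
where \(\iota_g=-1\) for odd Maass forms and \(\iota_g=1\) otherwise. If \(g\in\mathcal B_k\) then \(\gamma_g^+=0\) and \(\gamma_g^-(s)=i^k(2\pi)^{2s-1}\Gamma(1-s+\nu)/\Gamma(s+\nu)\). In all cases \(\gamma_g^\pm\) is holomorphic for \(\Re s<1\).

\begin{lemma}[Functional Equation {\cite[Ch.~1]{jutila}, \cite{meurman}, \cite[Lemma 3.7]{motohashi}}]\label{fe}
Let \(a\bar a\equiv1\Mod q\) and \(D_g(s,a/q)=\sum_{n\geq1}\lambda_g(n)e(an/q)n^{-s}\). If \(g\in\mathcal B\) then \(D_g(s,a/q)\) is entire. If \(g=E_r\) then \(D_g(s,a/q)-q^{1-2s}\zeta(s+ir)\zeta(s-ir)\) is entire. These functions grow polynomially in vertical strips, and
\[D_g(s,a/q)=q^{1-2s}\sum_\pm\gamma_g^\pm(s)D_g(1-s,\pm\bar a/q).\]
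\end{lemma}

\begin{lemma}\label{gammalem}
The following hold uniformly in \(g\).
\begin{enumerate}[label=(\roman*)]
\item\label{gammai} For real \(t\) and integers \(J\geq0\), we have \(\gamma_g^\pm(1/2-J+it)\ll_J(1+|t|+|\nu|)^{2J}\).
\item\label{gammaii} For \(|t|\geq2|\nu|+2\), we have
\[\gamma_g^+(\tfrac12+it)\ll e^{-|t|},\qquad\gamma_g^-(\tfrac12+it)=e^{i\vartheta_g(t)}+O(e^{-|t|}),\]
where \(\vartheta_g\) is smooth and real, and for each \(j\geq0\)
\[\frac{d^j}{dt^j}\Big\{\vartheta_g'(t)+\log\frac{t^2+\nu^2}{4\pi^2}\Big\}\ll_j|t|^{-2-j}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The reflection formula for \(\Gamma\) gives \(|G(1/2+it)|^{-2}=\sinh^2\pi t+\cos^2\pi\nu\). Hence \(|\gamma_g^-|^2+|\gamma_g^+|^2=1\) on the critical line. Part \ref{gammai} follows from this and the recurrence \(G(s-1)=(2\pi)^{-2}((1-s)^2-\nu^2)G(s)\). For \(|t|\geq2|\nu|+2\) we also get \(|\gamma_g^+|\leq|\cos\pi\nu|/|\sinh\pi t|\ll e^{-|t|}\), and so \(|\gamma_g^-|=1+O(e^{-|t|})\). Take \(\vartheta_g(t)\) to be a continuous argument of \(\gamma_g^-(1/2+it)\). Then
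\[\vartheta_g'(t)=2\log2\pi-\Re\sum_\pm\frac{\Gamma'}{\Gamma}(\tfrac12-it\pm\nu).\]
Now use Stirling's formula \((\Gamma'/\Gamma)(1/2+z)=\log z+O(|z|^{-2})\), which is valid for \(|\arg z|\leq3\pi/4\) and may be differentiated.
\end{proof}

Fix a smooth function \(V\) with compact support in \((0,\infty)\), equal to \(1\) on \([1/16,64]\). Given \(N\) and \(M\), set
\[P_g(t,\xi)=\sum_{m\geq1}\lambda_g(m)e(m\xi)\Big(\frac mN\Big)^{-it}V\Big(\frac mN\Big),\qquad P_g^*(t,\xi)=\sum_{m\leq M}\frac{\lambda_g(m)e(m\xi)}{m^{1/2-it}}.\]
We use Vorono\"i summation in the shape of the usual reflection principle.

\begin{lemma}[Reflection]\label{reflect}
Fix \(0<\eta<1\), let \(N\) be large and put \(Z=N^\eta\). Suppose \((a,q)=1\), \(q\leq N\), \(|\nu_g|+Z\leq T\leq N\) and \(|t|\leq3T\). If \(g\in\mathcal E\), suppose also that \(|t|\geq|\nu_g|+Z\). Let \(M=Zq^2T^2/N\). Then, up to a negligible error,
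\[P_g\Big(t,\frac aq\Big)=\frac{N^{1/2}}{2\pi}\sum_\pm\int_{-Z}^Z\tilde V(\tfrac12+iv)\Big(\frac N{q^2}\Big)^{i(t+v)}\gamma_g^\pm(\tfrac12+it+iv)P_g^*\Big(t+v,\pm\frac{\bar a}q\Big)dv.\]
\end{lemma}

\begin{proof}
By Mellin inversion,
\[P_g(t,a/q)=\frac1{2\pi i}\int_{(2)}\tilde V(s)N^{s+it}D_g(s+it,a/q)\,ds.\]
Move the line to \(\Re s=1/2-J\), with \(J\) a large integer. Poles occur only if \(g=E_r\). They lie at \(s=1-it\pm ir\), where \(|\Im s|\geq Z\). Integrating around them along a contour of bounded length, we see from the decay of \(\tilde V\) that their contribution is negligible.

Now apply Lemma \ref{fe} and expand the Dirichlet series. By (\ref{meansquare}) and Lemma \ref{gammalem}\ref{gammai}, the terms with \(m>M\) contribute
\[\ll_JN^{1/2}\Big(\frac MZ\Big)^J\sum_{m>M}\frac{|\lambda_g(m)|}{m^{1/2+J}}\ll N^{10}Z^{-J}.\]
For the remaining terms we move the line back to \(\Re s=1/2\), and discard the negligible range \(|\Im s|>Z\).
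\end{proof}

\subsection{The Delta Symbol}

The next identity is that of Duke, Friedlander and Iwaniec \cite{dfi}.

\begin{lemma}\label{delta}
Let \(C\) be large. There are a number \(\Omega\asymp C\) and flat functions \(\phi_c\), supported in \([-2,2]\), such that for every integer \(h\),
\[\mathbf 1_{h=0}=\frac1\Omega\sum_{c\leq2C}\frac1c\,\phi_c\Big(\frac h{cC}\Big)\sum_{q\mid c}\ \sideset{}{^*}\sum_{a\Mod q}e\Big(\frac{ah}q\Big).\]
\end{lemma}

\begin{proof}
Fix a non-zero smooth function \(\omega\geq0\) supported in \([1,2]\), and a smooth \(\phi\) supported in \([-1,1]\) with \(\phi(0)=1\). Let \(\Omega=\sum_c\omega(c/C)\). Pairing complementary divisors shows that
\[\Omega\,\mathbf 1_{h=0}=\phi\Big(\frac h{C^2}\Big)\sum_{c\geq1,\ c\mid h}\Big\{\omega\Big(\frac cC\Big)-\omega\Big(\frac{|h|}{cC}\Big)\Big\}.\]
Terms with \(c>2C\) vanish. Put \(\phi_c(u)=\phi(uc/C)(\omega(c/C)-\omega(|u|))\), and detect the condition \(c\mid h\) with additive characters.
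\end{proof}

\subsection{Mean Values and Oscillatory Integrals}

We need three standard facts. The first is the classical mean value theorem.

\begin{lemma}[Montgomery--Vaughan \cite{mv}]\label{mvlem}
Let \(I\) be an interval. If \(a_m\) is supported on the integers \(m\leq M\) of one residue class modulo \(\ell\), then
\[\int_I\Big|\sum_ma_mm^{it}\Big|^2dt\ll\Big(|I|+\frac M\ell\Big)\|a\|^2.\]
\end{lemma}

\begin{lemma}[Integration by Parts {\cite[Theorem 7.7.1]{hormander}}]\label{ibp}
Let \(b\) be flat and supported in a fixed interval, and let \(B\geq1\). Suppose that \(F\) is real, and that \(|F'|\asymp B\) and \(F^{(j)}\ll_jB\) for \(j\geq2\) on the support of \(b\). Then \(\int be^{iF}\ll_AB^{-A}\) for every \(A\).
\end{lemma}

\begin{lemma}[Stationary Phase {\cite[Theorem 7.7.5]{hormander}}]\label{sp}
Let \(a\) and \(\Phi\) be flat on a fixed open ball \(\mathcal D\subset\mathbb R^{2p}\), with \(\Phi\) real and \(a\) supported in a fixed compact subset. Suppose that \(x_0\in\mathcal D\) is a critical point of \(\Phi\), and that \(|\nabla\Phi(x)|\gg|x-x_0|\) on \(\mathcal D\). Then for \(T\geq1\) and any positive integer \(A\),
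\[\int ae^{iT\Phi}dx=\Big(\frac{2\pi}T\Big)^p\frac{e^{iT\Phi(x_0)}}{\det(-i\Phi''(x_0))^{1/2}}\sum_{j<A}T^{-j}(L_ja)(x_0)+O_A(T^{-A}).\]
Here \(L_j\) is a differential operator whose coefficients are polynomials in \(1/\det\Phi''(x_0)\) and the derivatives of \(\Phi\) at \(x_0\).
\end{lemma}

\section{Sums of Hecke Eigenvalues: Proof of Theorems \ref{thmsum} and \ref{thmorth}}\label{secsum}

Both theorems follow from a smoothed orthogonality relation in which \(g\) may be an Eisenstein series. We prove it in Section \ref{secorth}.

\begin{proposition}\label{prop}
For each \(0<\epsilon\leq1/2\) there is \(0<\delta\leq\epsilon/4\) with the following property. Let \(N\geq2\), \(f\in\mathcal B\) and \(g\in\mathcal B\cup\mathcal E\), with \(|\nu_f|,|\nu_g|\leq N^{1-\epsilon}\). Then for every smooth \(U\) supported in \([1/4,16]\),
\begin{equation}\label{propeq}
\sum_{n\geq1}\lambda_f(n)\lambda_g(n)U\Big(\frac nN\Big)=\mathbf 1_{f=g}\,c_fN\int U(y)\,dy+O\big(N^{1-\delta}\|U''\|_\infty\big).
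\end{equation}
\end{proposition}

In this section we may take \(x\) large. Let \(\delta\) be as in the proposition and put \(\Delta=x^{\delta/4}\). Choose a smooth \(U\) supported in \([1,2]\) with \(0\leq U\leq1\), such that \(U=1\) on \([1+\Delta^{-1},2-\Delta^{-1}]\) and \(U^{(j)}\ll_j\Delta^j\).

\begin{proof}[Proof of Theorem \ref{thmsum}, assuming Proposition \ref{prop}]
After renaming \(\epsilon\), we may suppose that \(\epsilon\leq1/6\) and \(|\nu_f|\leq x^{2-6\epsilon}\). Let \(x^{1-\epsilon}\leq y\leq x\), and write \(\Sigma=\sum_n\lambda_f(n)U(n/y)\). By (\ref{hecke}),
\begin{equation}\label{square}
\Sigma^2=\sum_{l\geq1}\sum_{a,b\geq1}\lambda_f(ab)U\Big(\frac{al}y\Big)U\Big(\frac{bl}y\Big).
\end{equation}
By (\ref{meansquare}), the terms with \(l>x^\epsilon\) contribute \(\ll x^{2-\epsilon+o(1)}\).

For the other terms we use Fourier inversion in the form
\[U(\alpha)U(\beta)=\int_{\mathbb R}U_r(\alpha\beta)\Big(\frac\alpha\beta\Big)^{ir}dr,\qquad U_r(z)=\frac1{2\pi}\int_{\mathbb R}U(\sqrt ze^{u/2})U(\sqrt ze^{-u/2})e^{-iru}du.\]
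The function \(U_r\) is supported in \([1,4]\), and two integrations by parts give \(\|U_r''\|_\infty\ll\Delta^4(1+|r|)^{-2}\). With \(N=(y/l)^2\), the inner sum in (\ref{square}) equals
\[\int_{\mathbb R}\sum_{n\geq1}\lambda_f(n)\lambda_{E_r}(n)U_r\Big(\frac nN\Big)dr.\]
Since \(N\geq x^{2-4\epsilon}\), we have \(N^{1-\epsilon}\geq x^{2-6\epsilon}\geq x\). So Proposition \ref{prop} applies when \(|r|\leq x\). For \(|r|>x\) we use (\ref{meansquare}). The integral is therefore \(\ll\Delta^4N^{1-\delta}\). Summing over \(l\) gives \(\Sigma^2\ll\Delta^4x^{2-2\delta}\), that is, \(\Sigma\ll x^{1-\delta/2}\).

By the Cauchy--Schwarz inequality and (\ref{meansquare}), \(\Sigma\) differs from \(\sum_{y<n\leq2y}\lambda_f(n)\) by at most \(x^{1+o(1)}\Delta^{-1/2}\). We sum over \(y=x/2^j\geq x^{1-\epsilon}\) with \(j\geq1\), and bound the remaining terms \(n\leq2x^{1-\epsilon}\) by (\ref{meansquare}). This gives \(S(x,f)\ll x^{1-\delta/9}\).
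\end{proof}

\begin{proof}[Proof of Theorem \ref{thmorth}, assuming Proposition \ref{prop}]
After renaming \(\epsilon\), we may suppose that \(K\leq x^{1-2\epsilon}\). If \(x^{1-\epsilon}\leq y\leq x\) then \(K\leq y^{1-\epsilon}\), so the proposition applies with \(N=y\). Choose a smooth \(U_1\geq\mathbf 1_{[1,2]}-U\), supported in \([1/2,3]\), with \(\int U_1\ll\Delta^{-1}\) and \(U_1''\ll\Delta^2\). The cost of replacing the condition \(y<n\leq2y\) by the weight \(U(n/y)\) is at most
\[\sum_n\big(\lambda_f(n)^2+\lambda_g(n)^2\big)U_1(n/y)\ll x^{1+o(1)}\Delta^{-1}+x^{1-\delta}\Delta^2,\]
by the proposition for the pairs \((f,f)\) and \((g,g)\). Applying it also to \((f,g)\), we obtain
\[\sum_{y<n\leq2y}\lambda_f(n)\lambda_g(n)=\mathbf 1_{f=g}\,c_fy+O(x^{1-\delta/5}).\]
Now sum over dyadic \(y\) as before.
\end{proof}

\section{Applications: Proof of Theorem \ref{thmapps}}\label{secapps}

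For part \ref{appi} we use the following lower bound. It is established in the proof of the first theorem of \cite{matomaki}, by refining an argument of \cite{klsw}.

\begin{lemma}[Matom\"aki]\label{matlem}
Let \(f\in\mathcal B_k\), and let \(y\) exceed a certain absolute constant. If \(\lambda_f(n)\geq0\) for all \(n\leq y\), then \(\sum_{n\leq y^{4/3}}\mu(n)^2\lambda_f(n)\gg y^{4/3}\).
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmapps}]
\ref{appi} Let \(\epsilon\) be small. Suppose that \(y\geq k^{3/8+\epsilon}\) and that \(\lambda_f(n)\geq0\) for \(n\leq y\). Put \(x=y^{4/3}\). We have \(\mu^2\lambda_f=h*\lambda_f\), where
\[\sum_{l\geq1}\frac{h(l)}{l^s}=\prod_p\Big(1+\frac{1-\lambda_f(p)^2}{p^{2s}}+\frac{\lambda_f(p)}{p^{3s}}\Big).\]
Deligne's bound gives \(\sum|h(l)|l^{-3/4}\ll1\). If \(l\leq x^{\epsilon/4}\) then \(x/l\geq k^{1/2+\epsilon}\), and Theorem \ref{thmsum} applies to \(S(x/l,f)\). For larger \(l\) we use the trivial bound. Taking \(\delta\leq1/4\), we find
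\[\sum_{n\leq x}\mu(n)^2\lambda_f(n)=\sum_{l\leq x}h(l)S(x/l,f)\ll x^{1-\delta}+x^{1-\epsilon/16}\log x.\]
By Lemma \ref{matlem} this forces \(y\ll1\).

\ref{appii} Suppose that \(x\geq K^{1+\epsilon}\) and that \(\lambda_f(p)=\lambda_g(p)\) for all primes \(p\leq x\). By (\ref{hecke}), \(\lambda_f(n)=\lambda_g(n)\) for all \(n\leq x\). Theorem \ref{thmorth}, applied to \((f,f)\) and to \((f,g)\), now gives \(c_fx\ll x^{1-\delta}\). Since \(c_f\gg K^{-\delta/2}\), it follows that \(x\ll1\).

\ref{appiii} Put \(K=|\nu_f|\), and let \(\delta\) be the exponent of Theorem \ref{thmsum} for \(\epsilon=1/10\). Split the Dirichlet series for \(L(s,f)\) into smooth dyadic pieces. The bound (\ref{weyl}) holds for all \(f\in\mathcal B\) with \(K\) in place of \(k\) \cite{jm}. By Mellin inversion, the piece with \(n\asymp x\) is therefore \(\ll x^{1/2-\sigma}K^{1/3+o(1)}\), locally uniformly in \(s=\sigma+it\). In particular the pieces sum to \(L(s,f)\) when \(\sigma>1/2\).

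At \(s=\sigma\), the pieces with \(x\geq K^{2/3+\delta}\) thus contribute \(\ll K^{\frac23(1-\sigma)-\delta(\sigma-\frac12)+o(1)}\). By Theorem \ref{thmsum} and partial summation, those with \(K^{3/5}\leq x\leq K^{2/3+\delta}\) contribute
\[\ll K^{(\frac23+\delta)(1-\sigma)-\frac35\delta+o(1)}\ll K^{\frac23(1-\sigma)-\frac\delta{10}+o(1)}.\]
By (\ref{meansquare}), the rest contribute \(\ll K^{\frac35(1-\sigma)+o(1)}\).
\end{proof}

\section{Orthogonality: Proof of Proposition \ref{prop}}\label{secorth}

\subsection{Sketch of Argument}

We separate \(\lambda_f\) from \(\lambda_g\) with the delta symbol, and apply Vorono\"i summation to each. This opening is familiar from work on subconvexity, see for instance \cite{sun}. However, we take the size \(C\) of the moduli to be a very small power of \(N\), and we do not remove either set of coefficients by the Cauchy--Schwarz inequality. With \(T=N/C^2\), the outcome is roughly
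\[\frac1N\sum_{n\approx N}\lambda_f(n)\lambda_g(n)\approx\frac1C\sum_{c\approx C}\frac1T\int_{t\approx T}\frac{\gamma_f^-(\frac12+it)}{\gamma_g^-(\frac12+it)}\sum_{\substack{m,n\approx T\\ m\equiv n\Mod c}}\frac{\lambda_f(m)\lambda_g(n)}{\sqrt{mn}}\Big(\frac mn\Big)^{it}dt.\]
Lemma \ref{mvlem} bounds the right side by \(N^{o(1)}\), which only recovers the trivial estimate. But each residue class now has about \(T/C\) members, a power fewer than the length of the integral. Moreover, the quotient of gamma factors is close to \(\exp(i(\nu_f^2-\nu_g^2)/t)\). If this oscillates, Theorem \ref{thmmvt} saves a power. If it does not, the conductor of \(f\times g\) is small enough for the convexity bound.

\subsection{Initial Reductions}

We may assume that \(N\) is large. Throughout this section we set
\begin{equation}\label{params}
\eta=\frac\epsilon{50},\qquad Z=N^\eta,\qquad K=N^{1-\epsilon}=NZ^{-50},\qquad C=Z^5,\qquad T_1=NZ^{-22}.
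\end{equation}
Let \(d=\lceil1+2/\eta\rceil\), and let \(\delta_0\) be as in Theorem \ref{thmmvt}. We prove the proposition with \(\delta=\delta_0/3\).

Fix a smooth \(W\) supported in \([1/8,32]\) and equal to \(1\) on \([1/4,16]\). Write \(W_\tau(y)=W(y)y^{-i\tau}\). Then
\[U(y)=\frac1{2\pi}\int_{\mathbb R}\tilde U(i\tau)W_\tau(y)\,d\tau,\qquad\tilde U(i\tau)\ll\frac{\|U''\|_\infty}{(1+|\tau|)^2}.\]
With \(W_\tau\) in place of \(U\), both the sum and the main term in (\ref{propeq}) are \(\ll N^{1+o(1)}\). So the range \(|\tau|>Z\) contributes \(\ll N^{1+o(1)}Z^{-1}\|U''\|_\infty\). It remains to show that for \(|\tau|\leq Z\),
\begin{equation}\label{goal}
\mathcal S\coloneqq\sum_n\lambda_f(n)\lambda_g(n)W_\tau\Big(\frac nN\Big)=\mathbf 1_{f=g}\,c_fN\int W_\tau(y)\,dy+O(N^{1-\delta}).
\end{equation}

Suppose first that \(|\nu_f^2-\nu_g^2|\leq NZ^{-2}\). We have
\[\mathcal S=\frac1{2\pi i}\int_{(2)}\tilde W(s-i\tau)N^s\frac{L(s,f\times g)}{\zeta(2s)}ds.\]
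Move the line to \(\Re s=1/2\). The pole, if there is one, gives the main term. By (\ref{convexity}) and the bound \(1/\zeta(1+2it)\ll\log(2+|t|)\), the new integral is \(\ll N^{1/2+o(1)}(Z^2K+NZ^{-2})^{1/2}\ll N^{1+o(1)}Z^{-1}\). This proves (\ref{goal}) in this case. From now on we assume
\begin{equation}\label{apart}
|\nu_f^2-\nu_g^2|>NZ^{-2}.
\end{equation}
In particular \(f\neq g\).

Lemma \ref{delta}, applied with \(h=m-n\), gives
\begin{equation}\label{afterdelta}
\mathcal S=\frac1\Omega\sum_{c\leq2C}\frac1c\sum_{q\mid c}\mathcal S(c,q),
\end{equation}
where
\[\mathcal S(c,q)=\sideset{}{^*}\sum_{a\Mod q}\sum_{m,n\geq1}\lambda_f(m)\lambda_g(n)e\Big(\frac{a(m-n)}q\Big)W_\tau\Big(\frac nN\Big)\phi_c\Big(\frac{m-n}{cC}\Big).\]
We may insert the factor \(V(m/N)V(n/N)\), which equals \(1\) on the support of the summand.

Fix \(c\) and \(q\), and put \(X=N/(cC)\). The function
\[\Psi(u,u')=W(e^{u'})\,\phi_c\big(Xe^{u'}(e^{u/X}-1)\big)\]
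is flat and has bounded support. Hence \(\Psi(u,u')=\iint\hat\Psi(\alpha,\beta)e^{-i\alpha u-i\beta u'}d\alpha\,d\beta\), where \(\hat\Psi\) lies in a bounded subset of the Schwartz space. Taking \(u=X\log(m/n)\), \(u'=\log(n/N)\) and \(\alpha=t/X\), we find
\begin{equation}\label{separated}
\mathcal S(c,q)=\frac1X\iint\hat\Psi\Big(\frac tX,\beta\Big)\Pi(t)\,dt\,d\beta,
\end{equation}
where
\[\Pi(t)=\sideset{}{^*}\sum_{a\Mod q}P_f\Big(t,\frac aq\Big)P_g\Big(\beta+\tau-t,-\frac aq\Big).\]
The range \(|\beta|>Z\) is negligible. For \(|\beta|\leq Z\) put \(\Xi(\alpha)=(1+|\beta|)^2\hat\Psi(\alpha,\beta)\). These functions again lie in a bounded subset of the Schwartz space.

Let \(\chi\) be a fixed smooth function supported in \([1/2,2]\) with \(\sum_{j\in\mathbb Z}\chi(y/2^j)=1\) for \(y>0\). We treat small and large \(t\) in the next two lemmas, both of which are uniform for \(|\beta|,|\tau|\leq Z\).

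\begin{lemma}[Small Frequencies]\label{small}
We have
\[\int_{|t|\leq T_1}|\Pi(t)|\,dt\ll qXN^{1+o(1)}Z^{-1}.\]
\end{lemma}

\begin{lemma}[Large Frequencies]\label{large}
Assume (\ref{apart}). For \(T_1\leq T\leq XZ\) and either sign,
\[\int\chi\Big(\pm\frac tT\Big)\Xi\Big(\frac tX\Big)\Pi(t)\,dt\ll qXN^{1+o(1)}(T^{-\delta_0}+Z^{-1}).\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop}, assuming Lemmas \ref{small} and \ref{large}]
In (\ref{separated}), insert the weights \(\chi(\pm t/T)\) with \(T=2^jT_1\) and \(j\geq0\). The complementary weight is bounded and supported in \(|t|\leq T_1\). The pieces with \(T>XZ\) are negligible, by the decay of \(\Xi\). Since \(T_1\geq N^{1/2}\) and \(\delta_0\leq\eta\), the two lemmas give \(\mathcal S(c,q)\ll qN^{1-\delta_0/2+o(1)}\). By (\ref{afterdelta}),
\[\mathcal S\ll\frac{N^{1-\delta_0/2+o(1)}}C\sum_{c\leq2C}\sum_{q\mid c}\frac qc\ll N^{1-\delta_0/3}.\]
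This proves (\ref{goal}).
\end{proof}

\subsection{Small Frequencies: Proof of Lemma \ref{small}}

Apply Lemma \ref{reflect} to the cusp form \(f\) with \(T=T_1\). As \(q\leq2Z^5\), the dual length satisfies \(M=Zq^2T_1^2/N\leq T_1\). The gamma factors are bounded on the critical line, so Lemma \ref{mvlem} and (\ref{meansquare}) give
\[\int_{|t|\leq T_1}|P_f(t,a/q)|^2dt\ll N^{1+o(1)}T_1=N^{2+o(1)}Z^{-22}.\]
For \(g\) we apply Lemma \ref{mvlem} directly, and obtain
\[\int_{|t|\leq T_1}|P_g(\beta+\tau-t,-a/q)|^2dt\ll N^{2+o(1)}.\]
By the Cauchy--Schwarz inequality, the integral in the lemma is \(\ll qN^{2+o(1)}Z^{-11}\). It remains to note that \(N=cCX\leq2Z^{10}X\).\qed

\subsection{Large Frequencies: Proof of Lemma \ref{large}}

Here \(T/2\leq|t|\leq2T\), with \(KZ^{28}\leq T\leq N\). So Lemma \ref{reflect} applies to both factors of \(\Pi(t)\), with \(M=Zq^2T^2/N\geq1\). By Lemma \ref{gammalem}\ref{gammaii}, up to a negligible error we may drop the terms involving \(\gamma^+\) and replace \(\gamma^-\) by \(e^{i\vartheta}\). The two powers of \(N/q^2\) combine to a unimodular factor independent of \(t\). The sum over \(a\) becomes the Ramanujan sum
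\[\sideset{}{^*}\sum_{a\Mod q}e\Big(\frac{\bar a(n-m)}q\Big)=\sum_{\ell\mid q,\ \ell\mid m-n}\ell\mu(q/\ell).\]
Therefore, apart from a negligible error, the integral in the lemma is
\begin{equation}\label{dual}
\ll\frac N{(1+T/X)^2}\sup_{|v_1|,|v_2|\leq3Z}\ \sum_{\ell\mid q}\ell\,\Bigg|\sum_{\substack{m,n\leq M\\ m\equiv n\Mod\ell}}a_mb_n\int w\Big(\pm\frac tT\Big)e^{i\Theta(t)}\Big(\frac mn\Big)^{it}dt\Bigg|,
\end{equation}
where
\begin{gather*}
a_m=\lambda_f(m)m^{-1/2+iv_1},\qquad b_n=\lambda_g(n)n^{-1/2+iv_2},\\
w(y)=(1+T/X)^2\chi(y)\,\Xi(\pm yT/X),\qquad\Theta(t)=\vartheta_f(t+v_1)+\vartheta_g(v_2-t).
\end{gather*}
The function \(w\) is flat, and \(\|a\|\|b\|\ll N^{o(1)}\) by (\ref{meansquare}).

We now check the hypotheses of Theorem \ref{thmmvt}. Put \(H=|\nu_f^2-\nu_g^2|/T\). Since \(T\leq XZ\leq NZ^{-4}\), the assumption (\ref{apart}) gives \(H\geq Z^2\). Also \(H\leq2K^2/T\leq T/Z\). As \(T^\eta\leq Z\), it follows that \(T^\eta\leq H\leq T^{1-\eta}\).

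For \(T/4\leq|t|\leq4T\), Lemma \ref{gammalem}\ref{gammaii} gives
\[\Theta'(t)=\log\frac{(t-v_2)^2+\nu_g^2}{(t+v_1)^2+\nu_f^2}+O(T^{-2})=\int_{\nu_f^2}^{\nu_g^2}\frac{du}{t^2+u}+O\Big(\frac ZT\Big).\]
(The numbers \(\nu_f^2\) and \(\nu_g^2\) are real.) In the last integral \(|u|\leq K^2\), so
\[\Theta'(t)=\frac{\nu_g^2-\nu_f^2}{t^2}+O\Big(\frac{HK^2}{T^3}+\frac ZT\Big).\]
These estimates may be differentiated in \(t\), and each derivative saves a factor \(T\) in the error terms. Define \(\psi(y)=(\Theta(\pm Ty)-\Theta(\pm T))/H\) on \([1/4,4]\). Then for a suitable \(s\in\{1,-1\}\) and every \(j\geq0\),
\[\frac{d^j}{dy^j}\Big\{\psi'(y)-\frac s{y^2}\Big\}\ll_j\frac{K^2}{T^2}+\frac ZH\ll\frac1Z.\]
Thus \(\psi\) is flat and \(|\psi^{(d)}|\gg1\).

For the lower sign we substitute \(-t\) for \(t\), which interchanges \(m\) and \(n\). In either case Theorem \ref{thmmvt} shows that (\ref{dual}) is
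\[\ll\frac{N^{1+o(1)}}{(1+T/X)^2}\sum_{\ell\mid q}\big(\ell T^{1-\delta_0}+ZM\big)\ll qXN^{1+o(1)}\Big(T^{-\delta_0}+\frac{Z^2qX}N\Big).\]
Finally \(qX/N\leq1/C=Z^{-5}\), and the lemma follows.\qed

\section{The Mean Value Theorem: Proof of Theorem \ref{thmmvt}}\label{secmvt}

\subsection{Sketch of Argument}

We bound the norm of a matrix \(\mathcal A\) by the trace of a high power of \(\mathcal A\mathcal A^*\). (Guth and Maynard \cite{gm} use the third power of a related matrix to study large values of Dirichlet polynomials.) After Poisson summation and stationary phase, the trace becomes an exponential sum in \(p\) variables, each of length at least about \(T^\eta\). Because \(H\) is a power smaller than \(T\), its phase is a small perturbation of \(H\sum_i\pm\psi(z_i)\).

Van der Corput's method saves only a very small power of \(T\) in a sum of this length. But the saving can be made once in \emph{every} variable, as in Birch's work on forms in many variables \cite{birch}. For large \(p\) this outweighs the dimension of the matrix, which is all that is lost in passing to the trace.

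In this section implied constants may depend on \(\eta\), \(d\), \(p\) and the constants in the hypotheses. We may assume that \(T\) is large, since otherwise the theorem follows from Lemma \ref{mvlem}.

\subsection{An Exponential Sum in Many Variables}

\begin{lemma}\label{vdc}
Let \(\eta,d,\delta_0,\psi,T,H\) be as in Theorem \ref{thmmvt}, and let \(p\geq1\). Let \(b\) be a flat function on \(\mathbb R^p\) supported in \([1/3,3]^p\), and let \(E\) be flat and real on this cube. Suppose \(0\leq\kappa\leq T^{-\eta}\) and \(R\gg T^\eta\), and put
\[F(\mathbf z)=\sum_{i=1}^p(-1)^i\psi(z_i)+\kappa E(\mathbf z).\]
If \(\mathcal L\) is any translate of \(R^{-1}\mathbb Z^p\), then
\[\Sigma\coloneqq R^{-p}\sum_{\mathbf z\in\mathcal L}b(\mathbf z)e^{iHF(\mathbf z)}\ll T^{-2\delta_0p}.\]
\end{lemma}

\begin{proof}
Define \(\rho>0\) by \(H\rho^{d-1}=T^{\eta/2}\). Since \(T^\eta\leq H\leq T\) and \(d-1\geq2/\eta\), we have \(T^{-\eta/2}\leq\rho\leq1\). In particular \(\rho R\gg T^{\eta/2}\). Let \(\mathcal H\) be the set of \(\mathbf h\in R^{-1}\mathbb Z^p\) with all coordinates in \([-\rho,\rho]\). For any function \(\alpha\) on \(\mathcal L\) supported in \([1/3,3]^p\), van der Corput's inequality reads
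\[\Big|R^{-p}\sum_{\mathbf z}\alpha(\mathbf z)\Big|^2\ll\frac1{\#\mathcal H}\sum_{\mathbf h\in\mathcal H}\Big|R^{-p}\sum_{\mathbf z}\alpha(\mathbf z+\mathbf h)\overline{\alpha(\mathbf z)}\Big|.\]
Applying it \(d-1\) times, together with the Cauchy--Schwarz inequality, gives
\begin{equation}\label{differenced}
|\Sigma|^{2^{d-1}}\ll\frac1{(\#\mathcal H)^{d-1}}\sum_{\mathbf h_1,\dots,\mathbf h_{d-1}\in\mathcal H}\Big|R^{-p}\sum_{\mathbf z\in\mathcal L}b_1(\mathbf z)e^{iF_1(\mathbf z)}\Big|.
\end{equation}
Here \(b_1\) is a product of translates of \(b\) and \(\bar b\), and so is flat. The phase is \(F_1=H\Delta_{\mathbf h_1}\cdots\Delta_{\mathbf h_{d-1}}F\), where \(\Delta_{\mathbf h}F(\mathbf z)=F(\mathbf z+\mathbf h)-F(\mathbf z)\).

If \(\mathbf z\) is in the support of \(b_1\), then the parallelepiped \(\{\mathbf z+\sum_ms_m\mathbf h_m:0\leq s_m\leq1\}\) has its vertices in \([1/3,3]^p\), and hence lies in that cube. Writing \(h_{m,i}\) for the coordinates of \(\mathbf h_m\), we therefore have for \(j\geq1\)
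\begin{equation}\label{derivs}
\partial_i^jF_1(\mathbf z)=(-1)^iH\prod_{m=1}^{d-1}h_{m,i}\int_{[0,1]^{d-1}}\psi^{(j+d-1)}\Big(z_i+\sum_ms_mh_{m,i}\Big)d\mathbf s+O_j(\kappa H\rho^{d-1}).
\end{equation}
The error term is \(O_j(T^{-\eta/2})\).

Put \(\theta=T^{-\eta/(4d)}\). Call the tuple \((\mathbf h_1,\dots,\mathbf h_{d-1})\) \emph{good} if there is an index \(i\) such that \(|h_{m,i}|\geq\theta\rho\) for all \(m\). For such an \(i\), the number \(B=H\prod_m|h_{m,i}|\) satisfies \(T^{\eta/4}\leq B\leq T^{\eta/2}\). As \(\psi^{(d)}\) has constant sign and \(|\psi^{(d)}|\asymp1\), it follows from (\ref{derivs}) that \(|\partial_iF_1|\asymp B\) and \(\partial_i^jF_1\ll_jB\).

Now apply Poisson summation in \(z_i\), with the other variables fixed. Lemma \ref{ibp} gives
\[\Big|\frac1R\sum_{z_i}b_1e^{iF_1}\Big|\leq\sum_{n\in\mathbb Z}\Big|\int b_1e^{iF_1}e(-nRz_i)\,dz_i\Big|\ll_AB^{-A}+\sum_{n\neq0}(|n|R)^{-A},\]
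where we used \(B=o(R)\). So the good tuples make a negligible contribution to (\ref{differenced}).

If a tuple is not good, then for \emph{each} \(i\) some \(|h_{m,i}|\) is less than \(\theta\rho\). These \(p\) conditions involve disjoint sets of coordinates. The proportion of such tuples is therefore \(\ll(\theta+(\rho R)^{-1})^p\ll\theta^p\). Bounding their contribution trivially, we get \(|\Sigma|^{2^{d-1}}\ll\theta^p\). Since \(\theta^{1/2^{d-1}}=T^{-2\delta_0}\), the lemma follows.
\end{proof}

\subsection{Reduction to a Trace}

By the Cauchy--Schwarz inequality, it suffices to prove Theorem \ref{thmmvt} when \(a_m\) and \(b_n\) are supported on a single residue class modulo \(\ell\). If \(M/\ell\geq T^{1-\eta}\), the result follows from Lemma \ref{mvlem}. So we assume \(M/\ell<T^{1-\eta}\).

Dividing \(m\) and \(n\) by \(\ell\) does not change \(m/n\). We may thus suppose that they run over the points of \(\Lambda\cap(0,T^{1-\eta}]\), where \(\Lambda\) is a translate of \(\mathbb Z\). The integral in the theorem equals \(T\mathcal K(m/n)\), where
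\[\mathcal K(y)=\int w(t)e^{i(H\psi(t)+Tt\log y)}dt.\]
By Lemma \ref{ibp}, \(\mathcal K(y)\) is negligible unless \(1/2<y<2\). We split \(m\) and \(n\) into dyadic blocks. Only equal or adjacent blocks interact, and any two such blocks lie in an interval \([Y,4Y]\) with \(0<Y\leq T^{1-\eta}\).

Fix a smooth function \(v\geq0\) supported in \([1/2,5]\) and equal to \(1\) on \([1,4]\). Consider the finite matrix
\[\mathcal A(m,n)=v(m/Y)\,v(n/Y)\,\mathcal K(m/n)\qquad(m,n\in\Lambda\cap[Y/2,5Y]).\]
By another application of the Cauchy--Schwarz inequality, this time over the pairs of blocks, it is enough to show that \(\mathcal A\) has operator norm \(\|\mathcal A\|\ll T^{-\delta_0}\).

\begin{lemma}[Bound for the Trace]\label{trace}
For every odd \(p\geq1\), we have \(\tr(\mathcal A\mathcal A^*)^{(p+1)/2}\ll T^{1-2\delta_0p}\).
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmmvt}, assuming Lemma \ref{trace}]
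Fix an odd \(p\geq1+1/\delta_0\). Then
\[\|\mathcal A\|^{p+1}\leq\tr(\mathcal A\mathcal A^*)^{(p+1)/2}\ll T^{1-2\delta_0p}\leq T^{-\delta_0(p+1)}.\qedhere\]
\end{proof}

\subsection{The Trace: Proof of Lemma \ref{trace}}

We multiply \(\psi\) by a fixed cutoff which is supported in \((1/4,4)\) and equals \(1\) on \([1/3,3]\). This extends \(\psi\) to a flat function on \(\mathbb R\), without changing \(\mathcal K\) or the values used in Lemma \ref{vdc}. Let \(w_i=w\) for even \(i\) and \(w_i=\bar w\) for odd \(i\). With the convention \(n_{p+1}=n_0\), the trace equals
\[\sum_{n_0,\dots,n_p\in\Lambda}\int_{\mathbb R^{p+1}}\prod_{i=0}^pv\Big(\frac{n_i}Y\Big)^2w_i(t_i)\exp\Big(i\sum_{j=0}^p\Big\{(-1)^jH\psi(t_j)+Tt_j\log\frac{n_j}{n_{j+1}}\Big\}\Big)dt_0\cdots dt_p.\]
Fix \(n_0\in[Y/2,5Y]\) and \(t_0\in[1/2,2]\), and take out the bounded factor \(v(n_0/Y)^2w(t_0)e^{iH\psi(t_0)}\). Let \(\mathcal J\) denote the remaining sum over \(n_1,\dots,n_p\) and integral over \(t_1,\dots,t_p\). There are \(O(T)\) values of \(n_0\), so it suffices to prove that \(\mathcal J\ll T^{-2\delta_0p}\).

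\subsubsection{Poisson Summation}

Put
\[R=\frac T{2\pi n_0}\gg T^\eta,\qquad\kappa=\frac HT\leq T^{-\eta}.\]
Since \(\Lambda=n_0+\mathbb Z\), Poisson summation replaces the sum over \(n_i\) by a sum over \(l_i\in\mathbb Z\) of integrals against \(e(-l_i(n_i-n_0))\). We substitute \(n_i=n_0e^{u_i}\), so that this character becomes \(\exp(-iT(l_i/R)(e^{u_i}-1))\). With \(u_0=u_{p+1}=0\), we have
\[\sum_{i=0}^pt_i\log\frac{n_i}{n_{i+1}}=\sum_{i=0}^pt_i(u_i-u_{i+1})=\sum_{i=1}^p(t_i-t_{i-1})u_i.\]
Finally, set \(z_0=t_0\) and \(z_i=z_{i-1}+l_i/R\). As \((l_1,\dots,l_p)\) runs over \(\mathbb Z^p\), the point \(\mathbf z=(z_1,\dots,z_p)\) runs once over a translate \(\mathcal L\) of \(R^{-1}\mathbb Z^p\). We arrive at
\begin{equation}\label{afterpoisson}
\mathcal J=n_0^p\sum_{\mathbf z\in\mathcal L}I(\mathbf z),\qquad I(\mathbf z)=\int_{\mathbb R^{2p}}a(\mathbf u,\mathbf t)e^{iT\Phi(\mathbf u,\mathbf t)}d\mathbf u\,d\mathbf t,
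\end{equation}
where \(a(\mathbf u,\mathbf t)=\prod_{i=1}^pe^{u_i}v(n_0e^{u_i}/Y)^2w_i(t_i)\) and
\[\Phi(\mathbf u,\mathbf t)=\sum_{i=1}^p\Big\{(t_i-t_{i-1})u_i-(z_i-z_{i-1})(e^{u_i}-1)+\kappa(-1)^i\psi(t_i)\Big\}.\]
The amplitude \(a\) is flat, and is supported where \(|u_i|\leq\log10\) and \(1/2\leq t_i\leq2\). For \(1\leq i\leq p\),
\begin{equation}\label{gradient}
\frac{\partial\Phi}{\partial u_i}=t_i-t_{i-1}-(z_i-z_{i-1})e^{u_i},\qquad\frac{\partial\Phi}{\partial t_i}=u_i-u_{i+1}+\kappa(-1)^i\psi'(t_i).
\end{equation}

Suppose that \(|\mathbf z|_\infty>100p\). Then for some \(i\) we have \(|z_i-z_{i-1}|\geq(|\mathbf z|_\infty-2)/p\geq98\). For this \(i\), (\ref{gradient}) shows that \(|\partial\Phi/\partial u_i|\asymp|\mathbf z|_\infty\) on the support of \(a\). The higher derivatives in \(u_i\) are \(\ll|\mathbf z|_\infty\), so Lemma \ref{ibp} gives \(I(\mathbf z)\ll_A(T|\mathbf z|_\infty)^{-A}\). Since \(n_0R\asymp T\), these \(\mathbf z\) contribute \(\ll_AT^{p-A}\) to (\ref{afterpoisson}), which is negligible.

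\subsubsection{Stationary Phase}

Now let \(|\mathbf z|_\infty\leq100p\). Fix a large ball \(\mathcal D\subset\mathbb R^{2p}\) whose interior contains the support of \(a\) and all the points \((\mathbf 0,\mathbf z)\). For the moment we regard \(\kappa\) as a free parameter.

When \(\kappa=0\), the system (\ref{gradient}) is triangular. The values of \(\partial\Phi/\partial t_i\) determine \(u_p,\dots,u_1\) in turn, and then the values of \(\partial\Phi/\partial u_i\) determine \(t_1,\dots,t_p\). Thus \(\nabla\Phi\) is a diffeomorphism of \(\mathbb R^{2p}\) with Jacobian \(\pm1\), and its inverse depends smoothly on \(\mathbf z\) and \(t_0\). Its only zero is \((\mathbf u,\mathbf t)=(\mathbf 0,\mathbf z)\), and
\begin{equation}\label{bilip}
|\nabla\Phi(x)-\nabla\Phi(x')|\gg|x-x'|\qquad(x,x'\in\mathcal D).
\end{equation}

The term in \(\Phi\) involving \(\kappa\) has second derivatives \(O(\kappa)\). So (\ref{bilip}) persists for all sufficiently small \(\kappa\), and \(\det\Phi''=\pm1+O(\kappa)\) on \(\mathcal D\). By the implicit function theorem, \(\Phi\) has a unique critical point
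\[x_0(\mathbf z,\kappa)=(\mathbf 0,\mathbf z)+O(\kappa)\]
in \(\mathcal D\), and this point is a flat function of \((\mathbf z,\kappa)\). The critical value is then flat as well. It vanishes at \(\kappa=0\). Its derivative in \(\kappa\) at that point is \(\sum_i(-1)^i\psi(z_i)\), because \(\nabla\Phi(x_0)=0\). By Taylor's theorem,
\[\Phi(x_0)=\kappa\sum_{i=1}^p(-1)^i\psi(z_i)+\kappa^2E(\mathbf z),\]
where \(E\) is real and flat, uniformly in \(\kappa\) and \(t_0\).

Return to \(\kappa=H/T\). Then \(T\Phi(x_0)=HF(\mathbf z)\), with \(F\) as in Lemma \ref{vdc}. In view of (\ref{bilip}), Lemma \ref{sp} applies and gives
\[I(\mathbf z)=\Big(\frac{2\pi}T\Big)^pb(\mathbf z)e^{iHF(\mathbf z)}+O_A(T^{-A}).\]
The function \(b\) is built from derivatives of \(a\) and \(\Phi\) at \(x_0(\mathbf z,\kappa)\), so it is flat. It vanishes unless \(x_0\) lies in the support of \(a\), so it is supported in \([1/3,3]^p\).

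There are \(O(R^p)\) points of \(\mathcal L\) with \(|\mathbf z|_\infty\leq100p\), and \(2\pi n_0/T=1/R\). Inserting the last formula into (\ref{afterpoisson}) therefore gives
\[\mathcal J=R^{-p}\sum_{\mathbf z\in\mathcal L}b(\mathbf z)e^{iHF(\mathbf z)}+O_A(T^{p-A}).\]
We take \(A=2p\) and apply Lemma \ref{vdc}, obtaining \(\mathcal J\ll T^{-2\delta_0p}\). This proves Lemma \ref{trace}, and with it Theorem \ref{thmmvt}.\qed

\end{document}
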